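\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\Cox{\hfill \Box}
\def\var{{\rm var}}
\def\cut{{\rm cut}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Stochastic domination across boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Broman, H\"aggstr\"om and Steif studied how much room there is in a
stochastic domination. We show that for ferromagnetic Gibbs measures, an
arbitrarily small increase of the external field makes enough room to
overcome every boundary condition. At any temperature, and on any graph of
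subexponential growth, the minus-boundary measure at field $h+\epsilon$
dominates the plus-boundary measure at field $h$, except in a boundary layer
whose width does not depend on the domain. There is no error term and no
mixing assumption. It follows that a block factor of an i.i.d.\ process lies
between the Gibbs measures at any two different fields, that Glauber dynamics
reaches equilibrium in bounded time up to an $\epsilon$-change of the field,
and that percolation of the spins is sharp throughout the supercritical phase.
\end{abstract}

\section{Introduction}\label{intro}

In \cite{BS} and \cite{BHS}, Broman, H\"aggstr\"om and Steif developed the
notion of $\epsilon$-movability, which asks whether a stochastic domination
survives a small amount of independent noise. Its purpose was to carry
arguments for independent percolation over to dependent systems such as the
Ising model. For two Gibbs measures with different external fields and the
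\emph{same} boundary condition, movability follows by comparing conditional
probabilities. In applications, however, the boundary conditions are rarely
the same. Whenever a configuration is explored or cut into blocks, the part
already seen acts on the rest, and at low temperature this influence need not
decay. We show here that a small increase of the field overcomes it completely.

Let $G$ be a connected graph with countable vertex set $S$. For $W\subseteq S$,
let $B(W,r)$ be the set of sites within distance $r$ of $W$, and put
$\overline W=B(W,1)$ and $\partial W=\overline W\setminus W$. We assume
throughout that $G$ has {\bf subexponential growth}, meaning that
$v(r):=\sup_x|B(x,r)|$ is finite and $v(r)^{1/r}\to1$.

We identify $\sigma\in\{0,1\}^S$ with its set of 1's, and write $\preceq$ both
for the coordinatewise order and for stochastic domination. We say that
$\mu\preceq\mu'$ {\bf on} $W$ if this holds for the projections to
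$\{0,1\}^W$. As in \cite{BHS}, $\pi_p$ is product measure with density $p$, and
$\mu^{(+,\delta)}$ (respectively $\mu^{(-,\delta)}$) is obtained from $\mu$ by
turning each 0 into a 1 (respectively each 1 into a 0) independently with
probability $\delta$. The pair $(\mu,\mu')$ is {\bf upwards $\delta$-movable}
if $\mu^{(+,\delta)}\preceq\mu'$, and {\bf downwards $\delta$-movable} if
$\mu\preceq(\mu')^{(-,\delta)}$.

We describe a model by the logarithms of its single-site conditional odds.

\begin{definition}\label{def:ferro}
A {\bf ferromagnet} on $G$ is a family $a=(a_x)_{x\in S}$ of functions
$a_x:\{0,1\}^S\to{\mathbb R}$, with $a_x(\sigma)$ not depending on $\sigma(x)$,
such that
\begin{description}
\item{\rm (a)} for all $x\ne y$ and all $\sigma$,
\[
a_x(\sigma\cup\{y\})-a_x(\sigma\setminus\{y\})
=a_y(\sigma\cup\{x\})-a_y(\sigma\setminus\{x\})\ge0;
\]
\item{\rm (b)} $\|a\|:=\sup_{x,\sigma}|a_x(\sigma)|<\infty$;
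\item{\rm (c)} $\var(r)\to0$ as $r\to\infty$, where $\var(r)$ is the supremum
of $|a_x(\sigma)-a_x(\sigma')|$ over all $x$ and all $\sigma,\sigma'$ that
agree on $B(x,r)$.
\end{description}
\end{definition}
No invariance is assumed, and the interaction may have infinite range. For
finite $\Lambda\subseteq S$, a boundary condition $\xi\in\{0,1\}^S$ and a field
$h\in{\mathbb R}$, the equality in (a) gives a unique probability measure
$\mu^\xi_{\Lambda,h}$ on the configurations that agree with $\xi$ off
$\Lambda$ such that
\begin{equation}\label{eq:odds}
\frac{\mu^\xi_{\Lambda,h}(\sigma\cup\{x\})}
{\mu^\xi_{\Lambda,h}(\sigma\setminus\{x\})}=e^{h+a_x(\sigma)},
\qquad x\in\Lambda .
\end{equation}
A {\bf Gibbs measure} at field $h$ is a measure having these as its conditional
distributions. The following facts are standard; see \cite{Geo,GHM}. Each $a_x$
is increasing, so by the Holley and FKG inequalities $\mu^\xi_{\Lambda,h}$ is
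stochastically increasing in $\xi$ and $h$ and has positive correlations. As
$\Lambda\uparrow S$, the measures $\mu^0_{\Lambda,h}$ and $\mu^1_{\Lambda,h}$
with constant boundary conditions increase and decrease, respectively, to Gibbs
measures $\mu^0_h$ and $\mu^1_h$. These are tail trivial, and every Gibbs
measure at field $h$ lies between them.

Two more definitions are needed. A {\bf block factor} is the law of a
configuration $Y$ such that, for some fixed $R$, each $Y(x)$ is a function of
the restriction to $B(x,R)$ of one i.i.d.\ process. In particular, it is
finitely dependent. In the {\bf Glauber dynamics} for $\mu^\xi_{\Lambda,h}$,
each site of $\Lambda$ is resampled at rate 1 according to (\ref{eq:odds}).
Here is our main result.

\begin{theorem}\label{thm:main}
Consider any ferromagnet on a graph of subexponential growth, and let
$\epsilon>0$.
\begin{description}
\item{\rm (I)} There exists $K=K(\epsilon)<\infty$ such that for all $h$, all
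finite $W\subseteq\Lambda\subseteq S$, and all $\xi,\xi'$ with
$\xi\preceq\xi'$ on $B(W,K)\setminus\Lambda$,
\[
\mu^\xi_{\Lambda,h}\preceq\mu^{\xi'}_{\Lambda,h+\epsilon}\quad\mbox{on }W .
\]
In particular, $\mu^1_{\Lambda,h}\preceq\mu^0_{\Lambda,h+\epsilon}$ on the set
of sites at distance more than $K$ from $S\setminus\Lambda$.
\item{\rm (II)} For every $h$ there is a block factor $\nu$ with
\[
\mu^1_h\preceq\nu\preceq\mu^0_{h+\epsilon}.
\]
The factor map commutes with every automorphism of $G$ that preserves $a$.
\item{\rm (III)} For every $h$ there exists $T<\infty$ such that for all finite
$\Lambda$, all $\xi$, all initial configurations in $\Lambda$ and all
$t\ge T$, the law $\lambda_t$ at time $t$ of the Glauber dynamics for
$\mu^\xi_{\Lambda,h}$ satisfies
\[
\mu^\xi_{\Lambda,h-\epsilon}\preceq\lambda_t\preceq\mu^\xi_{\Lambda,h+\epsilon}.
\]
\end{description}
\end{theorem}
The constants depend only on $\epsilon$, $h$ and upper bounds for $\|a\|$,
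$\var$ and $v$. They are therefore uniform over, for instance, all tori of a
given dimension. For finite range interactions on $\Z^d$, the proof gives
$K=O(\epsilon^{-1}\log\epsilon^{-1})$ as $\epsilon\to0$.

With $\epsilon=0$ and small errors allowed, statements of this kind are the
hallmarks of high temperature. Theorem \ref{thm:main} says that after an
arbitrarily small change of the field they hold exactly, at all temperatures,
including at critical points and at phase coexistence. Being stochastic
dominations, they apply to all increasing events at once, however large their
support and however small their probability.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:main}, the following hold.
\begin{description}
\item{\rm (i)} If $h<h'$, then $(\mu^1_h,\mu^0_{h'})$ is upwards and downwards
$\delta$-movable for some $\delta>0$.
\item{\rm (ii)} The Gibbs measure is unique for all but countably many $h$.
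\item{\rm (iii)} Let $\mu$ be a Gibbs measure at field $h$, let $W$ be finite,
and let $F$ be an event of positive probability that depends only on the sites
outside $B(W,K(\epsilon))$. Then
$\mu^1_{h-\epsilon}\preceq\mu(\,\cdot\,|F)\preceq\mu^0_{h+\epsilon}$ on $W$.
\end{description}
\end{corollary}

We now return to percolation, which motivated \cite{BS}. Call the sites with
value 1 {\bf open}, and let
\[
h_c:=\inf\{h:\mu^1_h(\mbox{there is an infinite open cluster})=1\}.
\]
Put $\Phi(n):=\min\{|\partial W|:n\le|W|<\infty\}$, which on $\Z^d$ is of order
$n^{(d-1)/d}$. For infinite $\Lambda$, we let $\mu^0_{\Lambda,h}$ be the
increasing limit of $\mu^0_{\Delta,h}$ as finite $\Delta\uparrow\Lambda$.

\begin{theorem}\label{thm:perc}
Suppose in addition that $G$ is infinite and that $a$ is invariant under a
transitive group of automorphisms of $G$. Let $h>h_c$.
\begin{description}
\item{\rm (i)} There exists $c>0$ such that for every Gibbs measure $\mu$ at
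field $h$ and every $n\geq 1$, the open cluster $C$ of a given site satisfies
\[
\mu(n\le|C|<\infty)\le c^{-1}e^{-c\Phi(n)} .
\]
\item{\rm (ii)} If $G=\Z^d$ with $d\ge3$ and $a$ is translation invariant, then
for some slab ${\mathbb S}=\Z^2\times\{-N,\ldots,N\}^{d-2}$ there is
$\mu^0_{{\mathbb S},h}$-a.s.\ an infinite open cluster.
\end{description}
\end{theorem}

Section \ref{examples} contains examples, and Section \ref{sec:bc} the central
argument. Sections \ref{sec:block} and \ref{sec:perc} draw its consequences,
and Section \ref{sec:proofs} completes the proofs of the results above.

We end the introduction with some background. For the nearest neighbour Ising
model in a nonzero field, the influence of the boundary is known to decay
exponentially \cite{SS,Ott}. Those results use special features of that model
and leave an error term. For translation invariant systems on $\Z^d$,
Corollary \ref{cor}(ii) is a classical consequence of the convexity of the
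pressure \cite{LM}. Domination of \emph{product} measures by Ising states is
studied in \cite{LigS,RS}, and codings of unbounded range in \cite{vdBS}. A
comparison with finite range models after a change of parameter, for connection
events, is the main step in the work \cite{DGRS} on the Gaussian free field. We
have not found Theorem \ref{thm:main} in the literature, even for the Ising
model. Its proof combines two older ideas. One is the coupling used by Gozlan,
Roberto, Samson and Tetali \cite{GRST} in their entropy proof of the four
functions theorem \cite{AD}. The other is to weigh a volume gain from the field
against a surface loss, as is done for the random field Ising model in
\cite{AP,DX}.

For product measures, Theorem \ref{thm:perc}(ii) is due to Grimmett and
Marstrand \cite{GM}, and part (i) on general transitive graphs is due to
Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. Our deduction of
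Theorem \ref{thm:perc} follows \cite{DERST} and \cite{BT,Sev}, with Theorem
\ref{thm:main}(I) taking the place of independence. Related results for the
random-cluster representations of Ising-type models, which rely on Lebowitz's
inequality, are in \cite{Bod,Sev,GKPPS}. For the subcritical phase of monotone
measures, see \cite{DRT}.

\section{Basic examples}\label{examples}

The first two examples indicate the scope of Definition \ref{def:ferro}.

\begin{example}{\rm
Let $J_{xy}=J_{yx}\ge0$ be such that $\sup_x\sum_{y\notin B(x,r)}J_{xy}$ is
finite for $r=0$ and tends to 0 as $r\to\infty$. Let $(g_x)$ be bounded, with
arbitrary signs. Then
\[
a_x(\sigma)=2g_x+2\sum_{y\ne x}J_{xy}(2\sigma(y)-1)
\]
is the Ising model with couplings $J_{xy}$ and external fields $g_x+h/2$. One
may add many-body terms $J_A\prod_{y\in A}\sigma(y)$ to the logarithm of the
weight, provided that the $J_A$ are nonnegative, bounded and of bounded range.
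}$\Cox$\end{example}

\begin{example}\label{ex:fk}{\rm
Let $S$ be the edge set of $\Z^d$, two edges being adjacent if they share an
endpoint. For $q\ge1$ and $b>0$, put $w(n)=1+(q-1)e^{-bn}$, $n\le\infty$. Let
$a_e(\sigma)=0$ if the endpoints of $e$ are connected in
$\sigma\setminus\{e\}$. Otherwise let
\[
a_e(\sigma)=\log\frac{w(n+n')}{w(n)w(n')},
\]
where $n$ and $n'$ are the numbers of vertices in their clusters. This is the
random-cluster model in a magnetic field, with $e^h=p/(1-p)$. It is a
ferromagnet because $w$ is decreasing, log-convex and tends to 1.
}$\Cox$\end{example}

Next we look at the hypotheses. For $W=\Lambda=\{x\}$, Theorem
\ref{thm:main}(I) states that $a_x(\xi)\le a_x(\xi')+\epsilon$ whenever
$\xi\preceq\xi'$ on $B(x,K)$. Thus the inequality in (a) and condition (c) are
both necessary for (I). In particular, our results do not cover Example
\ref{ex:fk} with $b=0$ and $q>1$.

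\begin{example}{\rm
For the low temperature Ising model on $\Z^2$ we have $\mu^1_0\ne\mu^0_0$, so
(I) and (II) fail for $\epsilon=0$. The growth condition cannot be dropped
either. On the 3-regular tree at low temperature there is an $h>0$ with
$\mu^0_h(\sigma(x)=1)<1/2$; see \cite[Chapter 12]{Geo}. By symmetry
$\mu^1_{-h}(\sigma(x)=1)>1/2$, and so $\mu^1_{-h}\not\preceq\mu^0_h$. See
\cite{JS} for other nonamenable graphs.
}$\Cox$\end{example}

\section{Movability and boundary conditions}\label{sec:bc}

In this section we prove the single-site case of Theorem \ref{thm:main}(I), and
then pass to general $W$.

\begin{proposition}\label{prop:site}
For every $\epsilon>0$ there exists $K=K(\epsilon)\geq 1$ such that, if
$x\in\Lambda$ with $\Lambda$ finite and $\xi\preceq\xi'$ on
$B(x,K)\setminus\Lambda$, then for all $h$
\[
\mu^\xi_{\Lambda,h}(\sigma(x)=1)\le\mu^{\xi'}_{\Lambda,h+\epsilon}(\sigma(x)=1).
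\]
\end{proposition}

We will often use the {\bf sequential coupling} of measures $\rho,\rho'$ on
$\{0,1\}^W$, where $W=\{x_1,\ldots,x_n\}$. Take independent uniform variables
$U_1,\ldots,U_n$ on $[0,1]$ and set
\[
X(x_i)=1_{\{U_i\le p_i\}},\qquad X'(x_i)=1_{\{U_i\le p_i'\}}.
\]
Here $p_i$ is the $\rho$-probability of a 1 at $x_i$ given the values
$X(x_1),\ldots,X(x_{i-1})$, and $p_i'$ is defined likewise from $\rho'$ and
$X'$. If $p_i\le p_i'$ whenever the earlier values are ordered, then
$X\preceq X'$. The next lemma gives a property of this coupling that requires
no ordering at all. We write $H$ for Shannon entropy.

\begin{lemma}\label{lem:entropy}
Let $(X,X')$ be the sequential coupling of any two probability measures on
$\{0,1\}^W$. For a deterministic $F\subseteq W$, put $D=F\cap(X\setminus X')$,
$Y=X\setminus D$ and $Y'=X'\cup D$. Then
\[
H(Y)+H(Y')\ge H(X)+H(X').
\]
\end{lemma}
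{\bf Proof.} Let ${\cal F}_i$ be generated by $X(x_j)$ and $X'(x_j)$ for $j<i$,
and let $\phi(p)$ be the entropy of a Bernoulli($p$) variable. Given
${\cal F}_i$, the variables $Y(x_i)$ and $Y'(x_i)$ have means $p_i$ and $p_i'$
if $x_i\notin F$. If $x_i\in F$, their means are $\min(p_i,p_i')$ and
$\max(p_i,p_i')$. In either case
\[
H(Y(x_i)|{\cal F}_i)+H(Y'(x_i)|{\cal F}_i)=\E[\phi(p_i)+\phi(p_i')].
\]
By the chain rule, the right-hand sides sum to $H(X)+H(X')$. The earlier
coordinates of $Y$ and $Y'$ are ${\cal F}_i$-measurable, and conditioning on
more information reduces entropy. Hence the left-hand sides sum to at most
$H(Y)+H(Y')$. $\Cox$

\medskip\noindent
{\bf Proof of Proposition \ref{prop:site}.}
Put $V=1+\var(0)$ and choose $L\ge1$ with $\var(L)\le\epsilon/2$. By
subexponential growth there is a $k\geq 1$ with
\begin{equation}\label{eq:k}
\Bigl(1+\frac{\epsilon}{2V}\Bigr)^k>v(kL).
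\end{equation}
We take $K=kL$. Write $\mu=\mu^\xi_{\Lambda,h}$ and
$\mu'=\mu^{\xi'}_{\Lambda,h+\epsilon}$, and let $p,p'\in(0,1)$ be their
probabilities of a 1 at $x$. Let $(X,X')$ be the sequential coupling on
$\Lambda$ of
\[
\mu(\,\cdot\,|\sigma(x)=1)\quad\mbox{and}\quad\mu'(\,\cdot\,|\sigma(x)=0),
\]
extended by $\xi$ and $\xi'$ off $\Lambda$. For $0\le j\le k$, let
\[
D_j=B(x,jL)\cap(X\setminus X'),\qquad b_j=\E|D_j|.
\]
The assumption on $\xi$ and $\xi'$ gives $D_j\subseteq\Lambda$. Since $b_0=1$
and $b_k\le v(kL)$, it follows from (\ref{eq:k}) that there is a deterministic
$j\in\{1,\ldots,k\}$ with
\begin{equation}\label{eq:slow}
V(b_j-b_{j-1})\le\frac\epsilon2\,b_{j-1}.
\end{equation}
Fix this $j$, and put $Y=X\setminus D_j$ and $Y'=X'\cup D_j$. Note that
$Y(x)=0$, that $Y'(x)=1$, and that $Y\preceq X'$ on $B(x,jL)$.

We first compare the weights of the old and the new configurations. List $D_j$
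as $y_1,\ldots,y_m$ and let $A_i=\{y_1,\ldots,y_{i-1}\}$. Adding these sites
one at a time, both to $Y$ and to $X'$, we get from (\ref{eq:odds}) that
\[
\log\frac{\mu(Y)\mu'(Y')}{\mu(X)\mu'(X')}
=\sum_{i=1}^m\bigl[\epsilon+a_{y_i}(X'\cup A_i)-a_{y_i}(Y\cup A_i)\bigr].
\]
Every term is at least $-V$. If $y_i\in D_{j-1}$, then $Y\preceq X'$ on
$B(y_i,L)$, and therefore
\[
a_{y_i}(Y\cup A_i)\le a_{y_i}((Y\cap X')\cup A_i)+\var(L)
\le a_{y_i}(X'\cup A_i)+\epsilon/2 .
\]
Such a term is thus at least $\epsilon/2$. By (\ref{eq:slow}),
\begin{equation}\label{eq:energy}
\E\log\frac{\mu(Y)\mu'(Y')}{\mu(X)\mu'(X')}
\ge\frac\epsilon2\,b_{j-1}-V(b_j-b_{j-1})\ge0 .
\end{equation}

Now recall that if a random configuration $Z$ takes its values in a set
$A\subseteq\{\sigma:\mu(\sigma)>0\}$, then Jensen's inequality gives
$H(Z)+\E\log\mu(Z)\le\log\mu(A)$, with equality if $Z$ has law
$\mu(\,\cdot\,|A)$. The same holds for $\mu'$. Combining this with
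(\ref{eq:energy}) and with Lemma \ref{lem:entropy} for
$F=\Lambda\cap B(x,jL)$, we obtain
\begin{align*}
\log(1-p)+\log p'&\ge H(Y)+H(Y')+\E\log[\mu(Y)\mu'(Y')]\\
&\ge H(X)+H(X')+\E\log[\mu(X)\mu'(X')]\\
&=\log p+\log(1-p').
\end{align*}
Hence $p'\ge p$. $\Cox$

\medskip\noindent
{\bf Proof of Theorem \ref{thm:main}(I).}
Couple the two projections on $W$ sequentially, and suppose that the values
chosen at $x_1,\ldots,x_{i-1}$ are ordered. With
$\Lambda'=\Lambda\setminus\{x_1,\ldots,x_{i-1}\}$, the two conditional measures
are $\mu^\zeta_{\Lambda',h}$ and $\mu^{\zeta'}_{\Lambda',h+\epsilon}$, where
$\zeta\preceq\zeta'$ on $B(W,K)\setminus\Lambda'$. Proposition \ref{prop:site}
gives $p_i\le p_i'$. $\Cox$

\medskip\noindent
We will also need movability for equal boundary conditions. This is essentially
contained in \cite{BS}, and we include the short proof.

\begin{lemma}\label{lem:mov}
Given $h<h'$, there exists $\delta\in(0,1)$ such that for all finite $\Lambda$,
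all $x\in\Lambda$ and all $\xi$,
\begin{equation}\label{eq:gap}
\mu^\xi_{\Lambda,h}(\sigma(x)=1)+\delta\le\mu^\xi_{\Lambda,h'}(\sigma(x)=1),
\end{equation}
and $(\mu^\xi_{\Lambda,h},\mu^\xi_{\Lambda,h'})$ is upwards and downwards
$\delta$-movable on $\Lambda$.
\end{lemma}
{\bf Proof.} The derivative of $\mu^\xi_{\Lambda,u}(\sigma(x)=1)$ in $u$ is
$\sum_{y\in\Lambda}{\rm Cov}(\sigma(x),\sigma(y))$. By positive correlations
this is at least the variance of $\sigma(x)$, which by (b) is bounded away from
0 for $u\in[h,h']$. This proves (\ref{eq:gap}).

Now generate $X$ and $X'$ with the two given laws site by site. If the earlier
values are ordered, then (\ref{eq:gap}) and monotonicity give
$p_i+\delta\le p_i'$. The maximum of $X(x_i)$ and a fresh Bernoulli($\delta$)
variable has conditional mean at most $p_i'$, so $X'(x_i)$ can be chosen above
it. This gives upwards movability. For downwards movability, choose $X(x_i)$
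below the minimum of $X'(x_i)$ and a fresh Bernoulli($1-\delta$) variable.
$\Cox$

\medskip\noindent
Movability is preserved under weak limits, so it also holds for the infinite
volume measures with constant boundary conditions.

\section{Block factors and Glauber dynamics}\label{sec:block}

In this section we prove parts (II) and (III) of Theorem \ref{thm:main}. Both
proofs use the familiar device of colouring the sites and sampling one colour
at a time by a local rule. We need the following two results.

\begin{description}
\item{\sc Product domination} \cite{LSS}. Given $\delta>0$ and $r$, there is an
$s>0$, depending only on $\delta$ and $v(r)$, with the following property. If a
random set contains each site with conditional probability at most $s$, given
its restriction to the sites at distance more than $r$ from that site, then its
law is dominated by $\pi_\delta$.
\item{\sc Censoring} \cite{PW}. Start from all 0's in $\Lambda$ and resample a
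deterministic finite sequence of sites according to (\ref{eq:odds}). Omitting
some terms of the sequence makes the resulting law stochastically smaller.
\end{description}

\noindent
{\bf Proof of Theorem \ref{thm:main}(II).}
Let $K=K(\epsilon/2)$, and let $\delta$ be given by Lemma \ref{lem:mov} for the
fields $h+\epsilon/2$ and $h+\epsilon$. Independently give each site a uniform
colour $\chi(x)\in\{1,\ldots,M\}$ and a uniform variable $U(x)\in[0,1]$. Let
$Z$ be the set of those $x$ that share their colour with another site of
$B(x,K)$. This set is $2K$-dependent and has density at most $v(K)/M$, so we
may fix $M$ so large that its law is dominated by $\pi_\delta$.

Put $Y=1$ on $Z$. For $x\notin Z$, let
\[
W_x=\{y\in B(x,K)\setminus Z:\chi(y)<\chi(x)\},\qquad
\Delta_x=B(x,K)\setminus W_x,
\]
and define, by induction on the colour,
\[
Y(x)=1_{\{U(x)\le q_x\}},\qquad q_x=\mu^{\zeta_x}_{\Delta_x,h}(\sigma(x)=1),
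\]
where $\zeta_x$ equals $Y$ on $W_x$ and 1 elsewhere. Then $Y(x)$ is determined
by the variables in $B(x,(M+1)K)$, and the construction commutes with the
automorphisms preserving $a$. Let $\nu$ be the law of $Y$.

Condition on the colours. Every finite subset of $S\setminus Z$ lies in a finite
set $F\subseteq S\setminus Z$ that contains $W_x$ for each $x\in F$. Enumerate
such an $F$ in order of increasing colour, and use the variables $U(x)$ to
construct the sequential coupling $(X,X')$ of $\mu^1_h$ and
$\mu^0_{h+\epsilon/2}$ on $F$. We claim that $X\preceq Y\preceq X'$ on $F$.

Suppose that this holds at the sites preceding $x$. Those among them that lie
in $B(x,K)$ form exactly the set $W_x$. Hence the conditional probability that
$X(x)=1$ is an average of the numbers $\mu^\xi_{\Delta_x,h}(\sigma(x)=1)$ over
boundary conditions $\xi$ with $\xi=X\preceq Y$ on $W_x$. By monotonicity it is
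at most $q_x$. Similarly, the conditional probability that $X'(x)=1$ is an
average of the numbers $\mu^{\xi'}_{\Delta_x,h+\epsilon/2}(\sigma(x)=1)$ with
$\xi'\succeq\zeta_x$ on $W_x=B(x,K)\setminus\Delta_x$. By Proposition
\ref{prop:site} it is at least $q_x$. This proves the claim.

Thus, for increasing $f$ depending on finitely many sites,
\[
\mu^1_h(f)\le\E[f(Y)|\chi]\le\int f(\sigma\cup Z)\,d\mu^0_{h+\epsilon/2}(\sigma).
\]
Averaging over the colours gives
$\mu^1_h\preceq\nu\preceq(\mu^0_{h+\epsilon/2})^{(+,\delta)}
\preceq\mu^0_{h+\epsilon}$. $\Cox$

\medskip\noindent
{\bf Proof of Theorem \ref{thm:main}(III).}
Interchanging 0 and 1 turns a ferromagnet into a ferromagnet, so it suffices to
prove the lower bound. Construct the dynamics from Poisson clocks and uniform
variables in the usual monotone way. We may then assume that it starts from all
0's in $\Lambda$.

Let $K=K(\epsilon/2)$, and let $\delta$ be given by Lemma \ref{lem:mov} for the
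fields $h-\epsilon/2$ and $h$. Choose $s$ such that the dynamics at field $h$
in any set of at most $v(K)$ sites, with any boundary condition, is within
total variation distance $\delta$ of equilibrium at time $s$. This is possible
because, by (b), the probability that all sites are set to 0 within unit time
is bounded below uniformly.

Colour $S$ greedily with $M=v(2K)$ colours $\chi(x)$, so that the balls
$B(x,K)$ around sites of the same colour are disjoint. For $x\in\Lambda$, put
\[
W_x=\{y\in\Lambda\cap B(x,K):\chi(y)<\chi(x)\},\qquad
\Delta_x=(\Lambda\cap B(x,K))\setminus W_x .
\]
For $1\le j\le M$, call the time interval $((j-1)s,js]$ stage $j$. During stage
$j$, keep only the updates in those sets $\Delta_x$ for which $\chi(x)=j$.
After time $T=Ms$, keep none. Let $X$ be the final configuration. By censoring,
applied conditionally on the clocks, the law of $X$ is dominated by $\lambda_t$
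for all $t\ge T$.

Next define $Y$ on $\Lambda$ by induction on the colour. Let $\zeta_x$ equal
$Y$ on $W_x$, $\xi$ off $\Lambda$, and 0 elsewhere. During stage $\chi(x)$, run
the dynamics in $\Delta_x$ with boundary condition $\zeta_x$, starting from all
0's and using the same clocks and uniform variables. Let $Y(x)$ be the final
value at $x$. Sites of colour $j$ are not updated after stage $j$, so
monotonicity and induction give $Y\preceq X$ on $\Lambda$.

Given the earlier stages, the variables $Y(x)$ of colour $j$ are independent.
The conditional probability that $Y(x)=1$ is at least
\[
\mu^{\zeta_x}_{\Delta_x,h}(\sigma(x)=1)-\delta
\ge\mu^{\zeta_x}_{\Delta_x,h-\epsilon/2}(\sigma(x)=1)
\ge\mu^{\zeta}_{\Delta_x,h-\epsilon}(\sigma(x)=1)
\]
for every $\zeta$ with $\zeta\preceq Y$ on $W_x$ and $\zeta=\xi$ off $\Lambda$.
Here we used (\ref{eq:gap}) and Proposition \ref{prop:site}. As in the previous
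proof, the sequential coupling in order of increasing colour shows that the law
of $Y$ dominates $\mu^\xi_{\Lambda,h-\epsilon}$ on $\Lambda$. $\Cox$

\section{Further results on percolation}\label{sec:perc}

Throughout this section the assumptions of Theorem \ref{thm:perc} are in force.
For $A\subseteq S$, let $C_A=C_A(\sigma)$ be the set of sites reachable from
$A$ by a path whose sites outside $A$ are all open. The sites of
$\partial C_A$ are closed, and the event $\{C_A=C\}$ depends only on the sites
in $\overline C$. For finite $A$, put
\[
\cut(A)=\min\{|\partial W|:A\subseteq W,\ W\mbox{ finite}\}.
\]

\begin{proposition}\label{prop:surface}
For $h>h_c$ there exists $c>0$ such that for all finite
$\emptyset\ne A\subseteq\Lambda$, all $\xi$ and all $n\geq 0$,
\[
\mu^\xi_{\Lambda,h}\bigl(\overline{C_A}\subseteq\Lambda,\ \cut(C_A)\ge n\bigr)
\le c^{-1}e^{-cn}.
\]
\end{proposition}
The main step is the following lemma, whose proof adapts the exploration of
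\cite{DERST}.

\begin{lemma}\label{lem:touch}
For $h_2>h_c$ and $\alpha\in(0,1/5)$ there exists $\ell$ with the following
property. Let $\Lambda$ be finite, let $C\ne\emptyset$ satisfy
$\overline C\subseteq\Lambda$, and put $\Gamma=\Lambda\setminus\overline C$ and
$P=\partial\overline C$. Then for all integers $0\le t\le\cut(C)/(\ell+1)$,
\[
\mu^0_{\Gamma,h_2}\bigl(|P\cap C_{S\setminus\Lambda}|\ge t\bigr)\ge(1-5\alpha)^t .
\]
\end{lemma}
{\bf Proof.} Fix $h_c<h_0<h_1<h_2$, and put $K=K(h_1-h_0)$ and
$\theta=\mu^1_{h_0}$. Let $\delta$ be given by Lemma \ref{lem:mov} for $h_1$
and $h_2$. Let $\kappa>0$ be a lower bound for the $\theta$-probability that a
site is closed given all other sites. We choose further constants in the
following order.
\begin{itemize}
\item Take $\eta>0$ such that $B(\gamma,K+2)$ is dominated by $\pi_{\delta/2}$
when $\gamma$ has law $\pi_\eta$. This is possible by product domination. Then
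take $m$ with $(1-\eta)^m\le\alpha$.
\item Take $r$ such that
$\theta(C_{B(x,r)}\mbox{ is finite})\le\kappa^{2m}\alpha^2$ for all $x$. This
is possible because $\theta$ is invariant and a.s.\ has an infinite cluster.
\item Take $\eta'>0$ such that $B(\gamma',r+K+3)$ is dominated by
$\pi_{\delta/2}$ when $\gamma'$ has law $\pi_{\eta'}$. Then take $\ell$ with
$(1-\eta')^\ell\le\alpha$.
\end{itemize}
Let $\omega$ have law $\mu^0_{\Gamma,h_1}$, with $\omega,\gamma,\gamma'$
independent. By Lemma \ref{lem:mov}, the law of
\[
\tau=\Gamma\cap\bigl(\omega\cup B(\gamma,K+2)\cup B(\gamma',r+K+3)\bigr)
\]
is dominated by $\mu^0_{\Gamma,h_2}$. It therefore suffices to prove the bound
for $\tau$.

We explore in steps, stopping if a step fails. After $j$ successful steps we
will have found a set $I$ with
\[
S\setminus\Lambda\subseteq I\subseteq C_{S\setminus\Lambda}(\tau),\qquad
|P\cap I|\ge j,
\]
having inspected $\omega$ and $\gamma$ only on $\overline I$, and $\gamma'$ at
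no more than $\ell j$ sites. Initially $I=S\setminus\Lambda$. It suffices to
show that as long as $|P\cap I|<t$, the next step succeeds with conditional
probability at least $1-5\alpha$.

Let $G'$ be $G$ with $\overline C$ removed, and write $B'$ for balls in $G'$.
Put
\[
R_1=P\setminus I,\quad R_2=I,\quad N_i=B'(R_i,K+2),\quad
U=S\setminus(\overline C\cup N_1\cup N_2).
\]
A path can enter $\overline C$ only from $P$, so every site of the finite set
$U$ is at distance more than $K+2$ from $\overline C\cup I$ in $G$. This has
two consequences. First, $\gamma$ has not been inspected on $\overline U$.
Second, by Theorem \ref{thm:main}(I),
\begin{equation}\label{eq:fresh}
\mbox{the conditional law of $\omega$ dominates $\theta$ on $U$.}
\end{equation}

For a set $D$ of sites of $G'$, let $Q(D)$ consist of the sites reachable from
$D\cap U$ by a path in $U$ whose sites outside $D$ are open. Put
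$Z_i(D)=N_i\cap\partial Q(D)$. This set depends only on the configuration in
$U$, and it increases both with the configuration and with $D$. Call $D$
\emph{$i$-good} if
\[
D\cap N_i\ne\emptyset\quad\mbox{or}\quad\theta(|Z_i(D)|\ge m)\ge1-\alpha .
\]
Supersets of $i$-good sets are $i$-good. Call a site $x$ of $G'$ a
\emph{midpoint} if $B'(x,r+1)$ is both 1-good and 2-good. We make two claims.
\begin{description}
\item{\sc Claim 1.} Every ball $B'(x,r)$ is 1-good or 2-good.
\item{\sc Claim 2.} There are at least $\cut(C)-|P\cap I|$ midpoints.
\end{description}

For {\sc Claim 1}, we may assume that $D=B'(x,r)$ lies in $U$. It then avoids
$P$, and so equals $B(x,r)$. If all sites of $Z_1(D)\cup Z_2(D)$ are closed,
then $C_D=Q(D)$ is finite. Conditioning on the configuration in $U$ gives
\[
\kappa^{2m}\,\theta(|Z_1(D)|<m,\ |Z_2(D)|<m)\le\theta(C_D\mbox{ is finite})
\le\kappa^{2m}\alpha^2 .
\]
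By positive correlations, one of the two decreasing events on the left has
probability at most $\alpha$.

For {\sc Claim 2}, consider a path in $G'$ from $R_1$ to $R_2$, and let $x$ be
its first site for which $B'(x,r)$ is 2-good. Either $x\in R_1$, or, by
{\sc Claim 1}, the ball of radius $r$ around the preceding site is 1-good. In
both cases $x$ is a midpoint. Any path from $C$ to $S\setminus\Lambda$ steps
into $P$ after its last visit to $\overline C$, so it meets $P\cap I$ or a
midpoint. Let $W$ be the set of sites reachable from $C$ without doing so. Then
$C\subseteq W\subseteq\Lambda$, and $\partial W$ consists of midpoints and
sites of $P\cap I$. The claim follows.

We now describe the step. Since $j\le|P\cap I|<t$, {\sc Claim 2} provides at
least $\ell t\ge\ell j+\ell$ midpoints. Choose $\ell$ of them at which
$\gamma'$ has not been inspected, and inspect it there. If none of them is in
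$\gamma'$, the step fails. Otherwise let $x$ be the first that is, and put
$D=B'(x,r+1)$. Find $Q=Q(D)$ in $\omega$, which requires inspecting only
$\overline Q\cap U$, and inspect $\gamma$ on $\partial Q$. The step succeeds if
\[
D\cap N_i\ne\emptyset\quad\mbox{or}\quad Z_i(D)\cap\gamma\ne\emptyset,
\qquad\mbox{for both $i=1$ and $i=2$.}
\]
By (\ref{eq:fresh}) and the choice of $m$ and $\ell$, it fails with conditional
probability at most $\alpha+2(\alpha+\alpha)=5\alpha$.

If the step succeeds, choose for each $i$ a site $y_i$ in $D\cap N_i$ or in
$Z_i(D)\cap\gamma$, and a path in $G'$ of length at most $K+2$ from $y_i$ to
$R_i$. This path lies in $B(x,r+K+3)$ or in $B(\gamma,K+2)$, respectively.
Hence the union of $D$, $Q$ and the two paths is a connected subset of
$\tau\cup(S\setminus\Lambda)$ that meets both $I$ and $P\setminus I$. Adding it
to $I$ gives all the required properties for $j+1$. $\Cox$

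\medskip\noindent
{\bf Proof of Proposition \ref{prop:surface}.}
We use a two-layer argument as in \cite{Hut,DERST}, with downwards movability
providing the lower layer. Fix $h_2\in(h_c,h)$, and let $\delta$ be given by
Lemma \ref{lem:mov} for $h_2$ and $h$. Let $\sigma$ have law
$\mu^\xi_{\Lambda,h}$, and obtain $\tilde\sigma$ from it by closing each open
site of $\Lambda$ independently with probability $\delta$. Given $\tilde\sigma$
and the values of $\sigma$ off a site $y\in\Lambda$ with $\tilde\sigma(y)=0$,
the odds that $\sigma(y)=1$ are $\delta e^{h+a_y(\sigma)}$. So this event has
conditional probability at least some constant $\beta\in(0,1)$.

Write $w=v(1)$. Choose $\alpha$ with $1-5\alpha=(1-\beta)^{1/(2w)}$, take
$\ell$ from Lemma \ref{lem:touch}, and put $t=\lfloor n/(\ell+1)\rfloor$. With
$J=C_{S\setminus\Lambda}(\tilde\sigma)$ and $C_A=C_A(\sigma)$, consider the
event
\[
F=\bigl\{\overline{C_A}\subseteq\Lambda,\ |\partial C_A\cap\partial J|\ge t/w\bigr\}.
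\]
If $\overline{C_A}\subseteq\Lambda$, then $J$ is disjoint from
$\overline{C_A}$, because $\partial C_A$ is closed.

For a lower bound on $\P(F)$, condition on $C_A=C$ and on the values of
$\sigma$ in $\overline C$, where $\overline C\subseteq\Lambda$ and
$\cut(C)\ge n$. By monotonicity and Lemma \ref{lem:mov}, $\tilde\sigma$ then
dominates $\mu^0_{\Gamma,h_2}$ on $\Gamma=\Lambda\setminus\overline C$. By
Lemma \ref{lem:touch}, $J$ contains $t$ sites of $\partial\overline C$ with
probability at least $(1-5\alpha)^t$. Each of these has a neighbour in
$\partial C\cap\partial J$. Therefore
\[
\P(F)\ge(1-\beta)^{t/(2w)}\,
\P\bigl(\overline{C_A}\subseteq\Lambda,\ \cut(C_A)\ge n\bigr).
\]

For an upper bound, condition instead on $\tilde\sigma$ and on the values of
$\sigma$ off $\partial J$. This determines
$C^*=C_A(\sigma\setminus\partial J)$. On $F$, the set $C_A$ avoids
$\partial J$ and so equals $C^*$. Thus $F$ requires that
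$\partial C^*\cap\partial J$ has at least $t/w$ sites, all of them closed in
$\sigma$. Since $\partial J\subseteq\Lambda$ and $\tilde\sigma=0$ on
$\partial J$, we get $\P(F)\le(1-\beta)^{t/w}$. The two bounds together prove
the proposition. $\Cox$

\medskip\noindent
For slabs we need one more ingredient, which we prove by the merging argument
of \cite{BT,Sev}. Let $G=\Z^d$, $\Lambda_n=\{-n,\ldots,n\}^d$ and
$\ell_n=\lceil(\log n)^{2/3}\rceil$. By \emph{layer $k$} we mean
$\{y:\|y\|_\infty=k\}$. Call a pair of configurations $(\omega,\gamma)$
{\bf $n$-regular} if
\begin{description}
\item{\rm (R1)} for every $x\in\Lambda_{3n}$, there is a path in
$\omega\cap\Lambda_{5n}$ from $x+\Lambda_{\ell_n}$ to layer $5n$;
\item{\rm (R2)} all clusters of $\omega\cap\Lambda_{4n}$ that meet both
$\Lambda_{2n}$ and layer $4n$ lie in a single cluster of
$(\omega\cup\gamma)\cap\Lambda_{4n}$.
\end{description}

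\begin{lemma}\label{lem:regular}
Let $d\ge3$, $h>h_c$ and $\delta>0$. If $\omega$ and $\gamma$ are independent
with laws $\mu^\xi_{\Lambda_{5n},h}$ and $\pi_\delta$, then the probability
that $(\omega,\gamma)$ is $n$-regular tends to $1$ as $n\to\infty$, uniformly
in $\xi$.
\end{lemma}
{\bf Proof.} Write $\ell=\ell_n$. There are at least $\ell^{d-1}$ disjoint rays
starting in $A=x+\Lambda_{\ell-1}$, so
$\cut(A)\ge\ell^{d-1}\ge(\log n)^{4/3}$. By Proposition \ref{prop:surface} and
a union bound over $x$, (R1) holds with probability tending to 1.

Fix an $\omega$ satisfying (R1). Put $s=\lfloor\sqrt n\rfloor$ and
$V_i=\Lambda_{3n-is}$ for $0\le i\le s$. Let ${\cal C}_i$ be the collection of
clusters of $\omega\cap\Lambda_{4n}$ that meet both $V_i$ and layer $4n$.
Divide ${\cal C}_i$ into classes according to connectivity in
$(\omega\cup(\gamma\setminus V_i))\cap\Lambda_{4n}$, and let $n_i$ be the
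number of classes.

Let $i<s$ and condition on $\gamma\setminus V_i$. Call a class of ${\cal C}_i$
\emph{deep} if it contains a member of ${\cal C}_{i+1}$. If there is at most
one deep class, then $n_{i+1}\le1$. Otherwise, let ${\cal A}$ be a deep class.
The shell $V_i\setminus V_{i+1}$ contains $\lfloor s/(2\ell+3)\rfloor$ disjoint
groups of $2\ell+3$ consecutive layers. The middle layer of each group is
connected, and it meets both a cluster in ${\cal A}$ and a cluster in
${\cal C}_i\setminus{\cal A}$. By (R1), each of its sites is within
$\|\cdot\|_\infty$-distance $\ell$ of a cluster in ${\cal C}_i$. Hence one of
its sites is within distance $\ell+1$ of clusters of both kinds. So each group
contains a path of at most $d(2\ell+3)$ sites joining ${\cal A}$ to another
class. The conditional probability that none of these paths lies in $\gamma$ is
at most
\[
\bigl(1-\delta^{d(2\ell+3)}\bigr)^{\lfloor s/(2\ell+3)\rfloor}\le e^{-n^{1/3}}
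\]
for large $n$, since $\ell=o(\log n)$. If every deep class is joined to another
class in this way, then $n_{i+1}\le n_i/2$.

Consequently, with probability at least $1-s|\Lambda_{4n}|e^{-n^{1/3}}$, we
have $n_{i+1}\le\max(1,n_i/2)$ for all $i<s$. For large $n$ we have
$n_0\le|\Lambda_{4n}|<2^s$, and then $n_s\le1$. Since
$V_s\supseteq\Lambda_{2n}$, this gives (R2). $\Cox$

\section{Proofs of main results}\label{sec:proofs}

Part (I) of Theorem \ref{thm:main} was proved in Section \ref{sec:bc}, and
parts (II) and (III) in Section \ref{sec:block}. The remaining statements now
follow quickly.

\medskip\noindent
{\bf Proof of Corollary \ref{cor}.}
By Theorem \ref{thm:main}(II), $\mu^1_u\preceq\mu^0_{u'}$ whenever $u<u'$.
Taking $u\in(h,h')$ and using Lemma \ref{lem:mov}, we get for small $\delta$
that
\[
(\mu^1_h)^{(+,\delta)}\preceq\mu^1_u\preceq\mu^0_{h'}
\quad\mbox{and}\quad
\mu^1_h\preceq\mu^0_u\preceq(\mu^0_{h'})^{(-,\delta)},
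\]
which is (i). Next, for fixed $x$, the open intervals
$\bigl(\mu^0_h(\sigma(x)=1),\mu^1_h(\sigma(x)=1)\bigr)$ are disjoint for
different $h$, so only countably many are nonempty. Ordered measures with the
same one-site marginals are equal, and (ii) follows. Finally, let
$\Lambda=B(W,K(\epsilon))$. On $W$, the measure $\mu(\,\cdot\,|F)$ is a mixture
of the measures $\mu^\xi_{\Lambda,h}$, and Theorem \ref{thm:main}(I) gives
\[
\mu^1_{h-\epsilon}\preceq\mu^1_{\Lambda,h-\epsilon}\preceq\mu^\xi_{\Lambda,h}
\preceq\mu^0_{\Lambda,h+\epsilon}\preceq\mu^0_{h+\epsilon}\quad\mbox{on }W.
\]
This proves (iii). $\Cox$

\medskip\noindent
{\bf Proof of Theorem \ref{thm:perc}.}
If the open cluster of a site $o$ is finite and has at least $n$ sites, then it
equals $C_{\{o\}}$ and $\cut(C_{\{o\}})\ge\Phi(n)$. To obtain (i), average
Proposition \ref{prop:surface} over $\xi$ with respect to $\mu$, and let
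$\Lambda\uparrow S$.

For (ii), fix $h_1\in(h_c,h)$, and let $\delta$ be given by Lemma \ref{lem:mov}
for $h_1$ and $h$. Let ${\mathbb S}$ be the slab with $N=5n$, and let $\omega$
and $\gamma$ be independent with laws $\mu^0_{{\mathbb S},h_1}$ and
$\pi_\delta$. By (c), the conditional laws of $\omega$ in finite subsets of
${\mathbb S}$ are still given by (\ref{eq:odds}). Regard $\Z^2$ as a subset of
$\Z^d$, and call $u\in\Z^2$ regular if $(\omega,\gamma)$, recentred at $nu$, is
$n$-regular. By Lemma \ref{lem:regular}, the conditional probability that $u$
is regular, given the status of all $u'$ with $\|u-u'\|_\infty>10$, tends to 1
uniformly as $n\to\infty$. By product domination, for large $n$ there is a.s.\
an infinite path of regular sites in $\Z^2$.

Let $u$ and $u'$ be regular neighbours. The path that (R1) provides from
$nu+\Lambda_{\ell_n}$ starts within distance $2n$ of both $nu$ and $nu'$, and
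ends at distance at least $4n$ from both. It therefore connects the two
clusters that (R2) singles out for $u$ and for $u'$. It follows that
$(\omega\cup\gamma)\cap{\mathbb S}$ a.s.\ has an infinite cluster. By Lemma
\ref{lem:mov}, its law is dominated by $\mu^0_{{\mathbb S},h}$. $\Cox$

\medskip\noindent
We close with two questions that the method leaves open. Does Theorem
\ref{thm:main}(II) hold for invariant ferromagnets on every amenable transitive
graph? And does it hold, with $p$ in the role of the field, for the
random-cluster model on $\Z^d$ without a magnetic field?

\begin{thebibliography}{99}

\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of two
families of sets, their unions and intersections, {\em Z. Wahrsch. Verw.
Gebiete} {\bf 43} (1978).

\bibitem{AP} M. Aizenman and R. Peled, A power-law upper bound on the
correlations in the 2D random field Ising model, {\em Comm. Math. Phys.}
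{\bf 372} (2019).

\bibitem{BT} I. Benjamini and V. Tassion, Homogenization via sprinkling,
{\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 53} (2017).

\bibitem{vdBS} J. van den Berg and J. E. Steif, On the existence and
nonexistence of finitary codings for a class of random fields, {\em Ann.
Probab.} {\bf 27} (1999).

\bibitem{Bod} T. Bodineau, Slab percolation for the Ising model, {\em Probab.
Theory Related Fields} {\bf 132} (2005).

\bibitem{BHS} E. I. Broman, O. H\"aggstr\"om and J. E. Steif, Refinements of
stochastic domination, {\em Probab. Theory Related Fields} {\bf 136} (2006).

\bibitem{BS} E. I. Broman and J. E. Steif, Dynamical stability of percolation
for some interacting particle systems and $\epsilon$-movability, {\em Ann.
Probab.} {\bf 34} (2006).

\bibitem{DX} J. Ding and J. Xia, Exponential decay of correlations in the
two-dimensional random field Ising model, {\em Invent. Math.} {\bf 224} (2021).

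\bibitem{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov and
V. Tassion, Supercritical sharpness of percolation, arXiv:2603.03257.

\bibitem{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo,
Equality of critical parameters for percolation of Gaussian free field level
sets, {\em Duke Math. J.} {\bf 172} (2023).

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, Sharp phase
transition for the random-cluster and Potts models via decision trees,
{\em Ann. of Math.} {\bf 189} (2019).

\bibitem{Geo} H.-O. Georgii, {\em Gibbs Measures and Phase Transitions},
de Gruyter, 1988.

\bibitem{GHM} H.-O. Georgii, O. H\"aggstr\"om and C. Maes, The random geometry
of equilibrium phases, in {\em Phase Transitions and Critical Phenomena}
{\bf 18}, Academic Press, 2001.

\bibitem{GRST} N. Gozlan, C. Roberto, P.-M. Samson and P. Tetali, Transport
proofs of some discrete variants of the Pr\'ekopa--Leindler inequality,
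arXiv:1905.04038.

\bibitem{GM} G. R. Grimmett and J. M. Marstrand, The supercritical phase of
percolation is well behaved, {\em Proc. Roy. Soc. London Ser. A} {\bf 430}
(1990).

\bibitem{GKPPS} T. S. Gunaratnam, D. Krachun, C. Panagiotis, R. Panis and
F. Severo, Supercritical sharpness for the random cluster representation of
real-valued spin models, arXiv:2608.18045.

\bibitem{Hut} T. Hutchcroft, Transience and anchored isoperimetric dimension of
supercritical percolation clusters, {\em Electron. J. Probab.} {\bf 28} (2023).

\bibitem{JS} J. Jonasson and J. E. Steif, Amenability and phase transition in
the Ising model, {\em J. Theoret. Probab.} {\bf 12} (1999).

\bibitem{LM} J. L. Lebowitz and A. Martin-L\"of, On the uniqueness of the
equilibrium state for Ising spin systems, {\em Comm. Math. Phys.} {\bf 25}
(1972).

\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by
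product measures, {\em Ann. Probab.} {\bf 25} (1997).

\bibitem{LigS} T. M. Liggett and J. E. Steif, Stochastic domination: the
contact process, Ising models and FKG measures, {\em Ann. Inst. H. Poincar\'e
Probab. Statist.} {\bf 42} (2006).

\bibitem{Ott} S. Ott, Weak mixing and analyticity of the pressure in the Ising
model, {\em Comm. Math. Phys.} {\bf 377} (2020).

\bibitem{PW} Y. Peres and P. Winkler, Can extra updates delay mixing?,
{\em Comm. Math. Phys.} {\bf 323} (2013).

\bibitem{RS} G. Ray and Y. Spinka, Characterizations of amenability through
stochastic domination and finitary codings, preprint, 2023.

\bibitem{SS} R. H. Schonmann and S. B. Shlosman, Complete analyticity for 2D
Ising completed, {\em Comm. Math. Phys.} {\bf 170} (1995).

\bibitem{Sev} F. Severo, Slab percolation for the Ising model revisited,
arXiv:2312.06831.

\end{thebibliography}

\end{document}
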